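\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.5cm,right=2.5cm,top=2.9cm,bottom=2.9cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Optimal decay for the Schr\"odinger--Poisson equation]{Optimal decay for large spherically symmetric solutions of the repulsive Schr\"odinger--Poisson equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that localized, spherically symmetric solutions of the repulsive Schr\"odinger--Poisson equation in $\R^3$ decay like free waves, whatever their size. In particular, we obtain the rate $t^{-3/2}$ and modified scattering in $L^\infty$. The result covers pure and mixed states, and it persists under small perturbations without symmetry.
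\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the decay of large solutions of the repulsive Schr\"odinger--Poisson, or Hartree, equation
\begin{equation}\label{SP}
i\partial_t u+\tfrac12\Delta u=\big(|x|^{-1}*|u|^2\big)u \ \mbox{ in } \R\times\R^3,\qquad u(0)=u_0 .
\end{equation}
The known decay estimates rest on lower bounds for the Coulomb energy
$$
D(g)=\int_{\R^3}\int_{\R^3}\frac{|g(x)|^2|g(y)|^2}{|x-y|}\,dx\,dy ,
$$
so we begin by recalling these bounds.

\begin{thm}[\cite{Lions,Ruiz,MMVS}]\label{thm-CS}
The inequality
\begin{equation}\label{CS}
\|g\|_{p}^p\le C\,\|\nabla g\|_{2}^{\frac{5p-12}{3}}\,D(g)^{\frac{6-p}{6}}
\end{equation}
holds for all $g\in C^1_c(\R^3)$ if and only if $3\le p\le 6$. It holds for all radial $g\in C^1_c(\R^3)$ if and only if $18/7<p\le 6$.
\end{thm}

Here and below, $\|\cdot\|_p$ is the norm of $L^p(\R^3)$. Fractional versions of Theorem~\ref{thm-CS} are due to Bellazzini, Ghimenti, Mercuri, Moroz, and Van Schaftingen \cite{BGMMVS}. Mallick and Nguyen \cite{MN} found the optimal radial range in the whole scale $\dot W^{s,p}$, $0<s\le1$.

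For data of finite energy and variance, the pseudo-conformal law of \eqref{SP} gives
\begin{equation}\label{PC}
\|(x+it\nabla)u(t)\|_2\le Ct^{1/2}\quad\mbox{ and }\quad D(u(t))\le Ct^{-1}\quad\mbox{ for } t\ge1 .
\end{equation}
Inserting \eqref{PC} in \eqref{CS} with $g=|u(t)|$, one finds
\begin{equation}\label{old}
\|u(t)\|_p\le Ct^{-(\frac23-\frac1p)}
\end{equation}
in the ranges of Theorem~\ref{thm-CS}. A free wave decays like $t^{-\theta_p}$, where
$$
\theta_p=3\Big(\frac12-\frac1p\Big).
$$
The two exponents agree only at $p=12/5$, which lies outside even the radial range. The free rate has been known for small solutions since the work of Hayashi and Naumkin \cite{HN}. To our knowledge, it has remained open for large solutions, for every $p>2$ and also under radial symmetry. We settle the spherically symmetric case.

To include mixed states, we let $u$ take values in a separable complex Hilbert space $\fh$, with norm $|\cdot|$. The choice $\fh=\mathbb C$ gives the scalar equation, and $\fh=\ell^2$ gives the Schr\"odinger--Poisson system with infinitely many orbitals. We call $u_0$ \emph{spherically symmetric} if for every $O\in SO(3)$ there is a unitary operator $\pi_O$ on $\fh$ such that $u_0(Ox)=\pi_Ou_0(x)$. Radial functions have this property. So does $u_0=(\sqrt{\lambda_n}\,e_n)_n$ if $\sum_n\lambda_n|e_n\rangle\langle e_n|$ is the spectral decomposition of a density matrix commuting with rotations. For $k=1,2$, set
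$$
\Sigma^k=\big\{g\in H^k(\R^3;\fh):\ |x|^kg\in L^2\big\},\qquad \|g\|_{\Sigma^k}=\|g\|_{H^k}+\big\||x|^kg\big\|_2 .
$$
Our main result is the following.

\begin{thm}\label{thm-main}
Let $k\in\{1,2\}$, let $u_0\in\Sigma^k$ be spherically symmetric, and let $u$ be the solution of \eqref{SP}. Assume that $2\le p<6$ if $k=1$, and that $2\le p\le\infty$ if $k=2$. Then, for $t\ge2$,
\begin{equation}\label{main-1}
\|u(t)\|_p\le Ct^{-\theta_p}\quad\mbox{ and }\quad \|(x+it\nabla)u(t)\|_2\le C\log t .
\end{equation}
Moreover, there is $W\in L^2\cap L^p$, independent of $p$, such that $\|W\|_2=\|u_0\|_2$, the potential $\Phi=|x|^{-1}*|W|^2$ is bounded, and
\begin{equation}\label{main-2}
\Big\|u(t)-(it)^{-\frac32}\,e^{\frac{i|x|^2}{2t}-i\Phi(\frac xt)\log t}\,W\Big(\frac xt\Big)\Big\|_p\le C\,t^{-\theta_p-\frac{k-\theta_p}{2}}(\log t)^m .
\end{equation}
The exponent $m$ is absolute, and $C$ depends only on $p$ and on a bound for $\|u_0\|_{\Sigma^k}$.
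\end{thm}

\begin{remark}
The assumption on $p$ says that $\theta_p<k$. Hence \eqref{main-2} yields $t^{\theta_p}\|u(t)\|_p\to\|W\|_p$, and the decay rate in \eqref{main-1} is exact for every $u_0\ne0$. For $k=2$ and $p=\infty$, the solution has size $t^{-3/2}$ and the error is $O(t^{-7/4}(\log t)^m)$.
\end{remark}

\begin{remark}
The repulsive sign is needed, since the attractive equation has radial standing waves.
\end{remark}

Our second result requires no symmetry. Let $\cG$ be the set of all $u_0\in\Sigma^1$ whose solution satisfies
\begin{equation}\label{def-G}
\|(x+it\nabla)u(t)\|_2=O(t^a)\ \mbox{ as } t\to+\infty,\ \mbox{ for some } a<1/4 .
\end{equation}

\begin{thm}\label{thm-open}
The set $\cG$ is open in $\Sigma^1$. The conclusions of Theorem~\ref{thm-main} hold for every $u_0\in\cG\cap\Sigma^k$, with $C$ depending on $p$ and $u_0$.
\end{thm}

\begin{remark}
By the two theorems, optimal decay holds on an open neighborhood of the set of all spherically symmetric data. We do not know whether $\cG=\Sigma^1$; the problem for arbitrary large data is not solved here.
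\end{remark}

Let us compare these statements with earlier work. Decay estimates for large solutions were obtained by Dias and Figueira \cite{DF}, by Hayashi and Ozawa \cite{HO}, who proved the rate $t^{-1/2}$ in $L^\infty$, and by Illner, Zweifel, and Lange \cite{IZL} for mixed states. The rates \eqref{old} for $3\le p\le6$ are those of S\'anchez and Soler \cite{SS}. For small data, see \cite{HN,KP,VH,PX} and, for infinitely many orbitals, \cite{NY}. Solutions with a prescribed large asymptotic profile were constructed by Ginibre and Velo \cite{GV2} and by Nakanishi \cite{Nak}.

The closest result is the recent theorem of Xie \cite{Xie}, which gives modified scattering in $L^2$ for all scalar data in $\Sigma^1$, with no symmetry and no smallness. Convergence in $L^2$ allows a vanishing fraction of the mass to disperse slowly, so it does not yield the free rate for any $p>2$. Theorem~\ref{thm-main} excludes this behavior for symmetric data, and it gives a polynomial rate of convergence. For the classical Vlasov--Poisson system, optimal decay under spherical symmetry goes back to Horst \cite{Horst}. His proof follows individual trajectories, which are not available for \eqref{SP}.

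\medskip
We now explain the proof. The quantity $t^{-1/4}\|(x+it\nabla)u(t)\|_2$ is invariant under the scaling of \eqref{SP}. Thus \eqref{PC} is supercritical, and the main task is to lower the exponent $1/2$ below $1/4$.

Like \cite{MN}, we exploit radial symmetry, and our argument has some resemblance to the idea behind the radial inequalities of that paper, which has its origin in \cite{Ruiz}. There, the Coulomb energy of a radial function is used as a weighted integral centered at the origin. The space is split at a radius determined by scaling, the two regions are treated with different weighted bounds, and a radial weighted inequality connects the result with the gradient. Since the range in Theorem~\ref{thm-CS} cannot be enlarged, we do not use that theorem. We split the Coulomb energy inside the pseudo-conformal law instead.

In the variable $y=x/t$, let $M(r)$ be the mass in the ball of radius $r$. We keep the Coulomb weight $tM/r$ where $M\gtrsim tr^3$, and replace it by $M^2/r^4$ where $M\lesssim tr^3$. We then add a virial term whose multiplier depends on $M$. The third derivatives of this multiplier are controlled by a new weighted inequality for radial functions (Lemma~\ref{lem-radial}). The outcome is a monotonicity formula (Proposition~\ref{pro-mono}), which gives \eqref{def-G} with $a=1/5$.

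Multipliers that depend on the solution are familiar from interaction Morawetz estimates \cite{CKSTT,PV}. Ours is built from a transport map, a device used by Serre \cite{Serre} in fluid dynamics. Correcting an energy by a cross term is standard in hypocoercivity \cite{Villani}. The removal of the phase in the last step follows \cite{HN}.

\medskip
Section~\ref{sect-mono} contains the radial inequality and the monotonicity formula. In Section~\ref{sect-decay}, we show that any subcritical bound improves to the optimal one, and we prove Theorems~\ref{thm-main} and~\ref{thm-open}.

\section{The monotonicity formula for spherically symmetric solutions}\label{sect-mono}

The first subsection fixes the notation and proves two inequalities. The formula is stated and proved in the second.

\subsection{Preliminaries}

We use the standard Cauchy theory for \eqref{SP}; see \cite{CG,GV1,HO,IZL}. For $u_0\in\Sigma^k$, there is a unique solution $u\in C(\R;\Sigma^k)$, and $\|u(t)\|_2=\|u_0\|_2$. On bounded time intervals, $u$ depends continuously on $u_0$ and is bounded in terms of $\|u_0\|_{\Sigma^k}$. Schwartz data give smooth solutions with values in the Schwartz class. These facts follow from Hardy's and Sobolev's inequalities, the conservation laws, and Gronwall's lemma, and their proofs do not depend on $\fh$. By uniqueness, spherical symmetry is preserved.

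For $t>0$, define $v$ by
\begin{equation}\label{def-v}
u(t,x)=(it)^{-3/2}e^{\frac{i|x|^2}{2t}}\,v(t,x/t).
\end{equation}
Then $v\in C((0,\infty);H^k)$ and
\begin{equation}\label{eq-v}
i\partial_tv+\frac1{2t^2}\Delta v=\frac1t\,\phi\,v,\qquad\mbox{where } \phi=|y|^{-1}*\rho,\quad \rho=|v|^2 .
\end{equation}
Let $\langle\cdot,\cdot\rangle$ be the inner product of $\fh$, linear in the second argument. Set
$$
j=\im\langle v,\nabla v\rangle,\qquad \Pi_{ln}=\re\langle\partial_lv,\partial_nv\rangle-\tfrac14\delta_{ln}\Delta\rho,\qquad K(t)=\|\nabla v(t)\|_2^2=\|(x+it\nabla)u(t)\|_2^2 .
$$
Integrals with no domain indicated are over $\R^3$. For Schwartz solutions, \eqref{eq-v} gives the usual balance laws
\begin{equation}\label{laws}
t\partial_t\rho=-\frac1t\dv j,\qquad t\partial_tj=-\frac1t\dv\Pi-\rho\nabla\phi,\qquad tK'=-2\int\nabla\phi\cdot j .
\end{equation}

The following weighted inequality is the main ingredient. We write $r=|y|$ and $f_r=\partial_rf$.

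\begin{lemma}\label{lem-radial}
Let $f\ge1$ be a radial function on $\R^3$ such that $f-1$ is a Schwartz function. Let $\bar f(r)$ be the mean value of $f$ on the ball $\{|y|<r\}$. Then
\begin{equation}\label{radial-1}
\int\frac{(f-\bar f)^2}{\bar f^{\,5/3}}\,\frac{f_r}{r}\le\int\frac{f_r^2}{\bar f^{\,2/3}} .
\end{equation}
Consequently, $\xi=\bar f^{\,1/3}$ satisfies
\begin{equation}\label{radial-2}
\int\Big(\xi^{-2}f_r^2+f_r\,\partial_r\dv(\xi y)\Big)\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Differentiating the identity $(r\xi)^3=3\int_0^rf(s)s^2\,ds$, we get
\begin{equation}\label{xi-r}
\xi+r\xi_r=f\xi^{-2}.
\end{equation}
Set $\eta=f\xi^{-3}-1$ and $q=rf_r\xi^{-3}$. By \eqref{xi-r},
\begin{equation}\label{eta-r}
r\xi_r=\xi\eta\quad\mbox{ and }\quad r\eta_r=q-3\eta(1+\eta).
\end{equation}
In polar coordinates, \eqref{radial-1} reads
\begin{equation}\label{radial-3}
\int_0^\infty\xi^4\,(q^2-q\eta^2)\,dr\ge0 .
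\end{equation}
Let $\Gamma(\eta)=2\eta^2+\frac13\eta^3$. It follows from \eqref{eta-r} that
\begin{align*}
\partial_r\big(r\xi^4\Gamma(\eta)\big)&=\xi^4\Big((1+4\eta)\Gamma(\eta)+(4\eta+\eta^2)(q-3\eta-3\eta^2)\Big)\\
&=\xi^4\Big(q(4\eta+\eta^2)-10\eta^2-\tfrac{20}3\eta^3-\tfrac53\eta^4\Big).
\end{align*}
Completing the square in $q$, we obtain
\begin{equation}\label{square}
\xi^4(q^2-q\eta^2)-\partial_r\big(r\xi^4\Gamma(\eta)\big)=\xi^4\Big((q-2\eta-\eta^2)^2+\tfrac23\eta^2\big((\eta+2)^2+5\big)\Big)\ge0 .
\end{equation}
The functions $\xi$ and $\eta$ are bounded, and $\eta=O(r^{-3})$ at infinity. Hence $r\xi^4\Gamma(\eta)$ vanishes at $0$ and at $\infty$. Integrating \eqref{square} gives \eqref{radial-3}.

By \eqref{xi-r}, we have $\dv(\xi y)=2\xi+f\xi^{-2}$. Therefore
$$
\partial_r\dv(\xi y)=\xi^{-2}f_r-2\eta\,\xi_r=\xi^{-2}f_r-\frac{2\xi\eta^2}{r}.
$$
Since $\xi\eta^2=(f-\bar f)^2\bar f^{\,-5/3}$, the integral in \eqref{radial-2} is twice the right-hand side of \eqref{radial-1} minus twice its left-hand side. This proves \eqref{radial-2}.
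\end{proof}

\begin{remark}
Identity \eqref{xi-r} says that the map $y\mapsto\xi y$ transports $f\,dy$ onto the Lebesgue measure.
\end{remark}

We next choose the weights. For the rest of this section, fix
$$
\kappa=\frac25\quad\mbox{ and }\quad\beta=\frac{\kappa^2}{6}=\frac2{75}.
$$
For $z\ge0$, set
\begin{equation}\label{def-gh}
\xi=\Big(1+\frac z\beta\Big)^{1/3},\qquad h(z)=\kappa(\xi-1),\qquad g(z)=\beta(\xi-1)^2(2\xi+1).
\end{equation}
Since $\xi\ge1$ and $g=2z-3\beta(\xi^2-1)$, we have
\begin{equation}\label{gh-bounds}
\tfrac12h^2\le g\le2z .
\end{equation}

\begin{lemma}\label{lem-algebra}
With primes denoting derivatives in $z$, let
$$
X=(1-\kappa)h-zh'+3zg'-2g-2z\quad\mbox{ and }\quad Y=zh+zg'-(2-\kappa)g .
$$
Then $X^2\le4\kappa\,\xi^{-2}\,Y$ for all $z\ge0$.
\end{lemma}

\begin{proof}
We have $z=\beta(\xi^3-1)$ and $z\frac{d}{dz}=\frac{\xi^3-1}{3\xi^2}\frac{d}{d\xi}$. Thus
$$
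zh'=\frac{\kappa(\xi^3-1)}{3\xi^2},\qquad zg'=\frac{2\beta(\xi-1)(\xi^3-1)}{\xi},\qquad 3zg'-2g-2z=-\frac{6\beta(\xi-1)}{\xi}.
$$
With the chosen values of $\kappa$ and $\beta$, this gives
$$
X=\beta(\xi-1)\,\frac{4\xi^2-11\xi-5}{\xi^2}\quad\mbox{ and }\quad Y=\kappa\beta(\xi-1)^2\,\frac{\xi^3-2\xi^2+2\xi+5}{\xi}.
$$
Using $4\kappa^2=24\beta$, we find
\begin{align*}
4\kappa\xi^{-2}Y-X^2&=\frac{\beta^2(\xi-1)^2}{\xi^4}\Big(24\xi(\xi^3-2\xi^2+2\xi+5)-(4\xi^2-11\xi-5)^2\Big)\\
&=\frac{\beta^2(\xi-1)^2}{\xi^4}\big(8\xi^4+40\xi^3-33\xi^2+10\xi-25\big)\\
&=\frac{\beta^2(\xi-1)^3}{\xi^4}\big(8\xi^3+48\xi^2+15\xi+25\big).
\end{align*}
The last expression is nonnegative because $\xi\ge1$.
\end{proof}

\subsection{Statement and proof of the formula}

Let $u_0\in\Sigma^1$ be spherically symmetric. Then $\rho$ is radial and $j(t,Oy)=Oj(t,y)$ for all rotations $O$. Hence $j=J\,y/r$ for a radial function $J$. Set
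$$
M(t,r)=\int_{|y|<r}\rho(t,y)\,dy\quad\mbox{ and }\quad z=\frac{M(t,r)}{t\,r^3}.
$$
By Newton's theorem,
\begin{equation}\label{Newton}
-\nabla\phi=t\,z\,y .
\end{equation}
From now on, the functions $\xi$, $h$, $g$, $X$, and $Y$ are evaluated at this $z$. Define
$$
V(t)=t\int h\,y\cdot j,\qquad B(t)=t^2\int g\,r^2\rho,\qquad L(t)=K(t)-V(t)+B(t).
$$
The choice $h=0$, $g=2z$ would give the usual pseudo-conformal energy $K+tD(v)$. Our weight $g$ behaves like $2z$ for large $z$ and like $z^2/(3\beta)$ for small $z$.

\begin{proposition}\label{pro-mono}
Let $u_0\in\Sigma^1$ be spherically symmetric. Then $L\ge K/2$, and $t^{-2/5}L(t)$ is nonincreasing on $(0,\infty)$. In particular,
\begin{equation}\label{K-25}
K(t)\le C\,t^{2/5}\quad\mbox{ for } t\ge1,
\end{equation}
where $C$ depends only on a bound for $\|u_0\|_{\Sigma^1}$.
\end{proposition}

\begin{proof}
The proof has three steps.

\medskip
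\noindent{\it Step 1: Bounds for $L$ and reduction to Schwartz data.}
By \eqref{gh-bounds} and Hardy's inequality,
\begin{equation}\label{weights}
\tfrac12t^2h^2r^2\le t^2g\,r^2\le\frac{2tM}{r}\le2t\int\frac{\rho}{|y|}\le4t\,\|u_0\|_2K^{1/2}.
\end{equation}
Since $|j|\le|v||\nabla v|$, it follows that $|V|\le(2BK)^{1/2}\le K/2+B$. Hence
$$
\tfrac12K\le L\le\tfrac32K+8t\,\|u_0\|_2^3K^{1/2}.
$$
Thus \eqref{K-25} is a consequence of the monotonicity.

Radial cutoffs and radial mollifiers approximate $u_0$ in $\Sigma^1$ by spherically symmetric Schwartz functions. At each fixed $t>0$, the corresponding functions $v$ converge in $H^1$, so $\rho$ and $j$ converge in $L^1$. The weights $hr$ and $gr^2$ converge at every $y\ne0$, and they are uniformly bounded by \eqref{weights}. Therefore $L(t)$ converges, and we may assume that $u_0$ is a Schwartz function.

In that case
$$
z=\frac{4\pi}{t}\int_0^1\rho(t,\lambda y)\lambda^2\,d\lambda
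$$
is smooth on $(0,\infty)\times\R^3$, and each of its derivatives is bounded, locally uniformly in $t$. This justifies the differentiations and integrations by parts below.

\medskip
\noindent{\it Step 2: The derivative of $L$.}
The continuity equation gives $\partial_tM=-4\pi r^2J/t^2$. Hence
\begin{equation}\label{z-der}
t\partial_tz=-z-\frac{4\pi J}{t^2r}\quad\mbox{ and }\quad r\partial_rz=\frac{4\pi\rho}{t}-3z .
\end{equation}
By \eqref{laws} and \eqref{Newton},
\begin{equation}\label{K-der}
tK'=2t\int z\,rJ .
\end{equation}
By \eqref{laws} and \eqref{z-der},
$$
tB'=2B-t^2\int g'\Big(z+\frac{4\pi J}{t^2r}\Big)r^2\rho+t\int\Big(2g+g'\Big(\frac{4\pi\rho}{t}-3z\Big)\Big)rJ .
$$
The two terms containing $\rho J$ cancel, and so
\begin{equation}\label{B-der}
tB'=t^2\int(2g-zg')\,r^2\rho+t\int(2g-3zg')\,rJ .
\end{equation}
In the same way, using the equation for $j$ and \eqref{Newton}, we obtain
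\begin{equation}\label{V-der}
tV'=t\int(h-zh')\,rJ-\frac{4\pi}{t}\int h'J^2+\int\nabla(hy):\Pi+t^2\int zh\,r^2\rho .
\end{equation}
Set $c=4\pi/(3\beta t)$, so that $4\pi h'/t=\kappa c\,\xi^{-2}$. Note that $hy=\kappa(\xi y-y)$ and $\int\operatorname{tr}\Pi=K$. Combining \eqref{K-der}, \eqref{B-der}, and \eqref{V-der} yields
\begin{equation}\label{L-der}
\kappa L-tL'=\kappa Q+t\int X\,rJ+t^2\int Y\,r^2\rho,
\end{equation}
where $X$ and $Y$ are as in Lemma~\ref{lem-algebra}, and
$$
Q=\int\nabla(\xi y):\Pi-c\int\xi^{-2}J^2 .
$$

\medskip
\noindent{\it Step 3: The right-hand side of \eqref{L-der} is nonnegative.}
Let $f=1+c\rho$. Its mean value on $\{|y|<r\}$ is
$$
\bar f=1+\frac{3cM}{4\pi r^3}=1+\frac z\beta=\xi^3 .
$$
Thus $\xi$ is the function associated with $f$ in Lemma~\ref{lem-radial}. By \eqref{xi-r}, the symmetric matrix $\nabla(\xi y)$ has the eigenvalue $f\xi^{-2}$ in the radial direction and the eigenvalue $\xi$ in the tangential directions. Dropping the tangential contribution, which is nonnegative, we get
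$$
Q\ge\int\xi^{-2}\Big((1+c\rho)|\partial_rv|^2-cJ^2\Big)+\frac14\int\rho_r\,\partial_r\dv(\xi y).
$$
Since $\langle v,\partial_rv\rangle=\frac12\rho_r+iJ$, the Cauchy--Schwarz inequality in $\fh$ gives $\rho|\partial_rv|^2-J^2\ge\frac14\rho_r^2$. As $f_r=c\rho_r$, we deduce from \eqref{radial-2} that
$$
Q\ge\int\xi^{-2}|\partial_rv|^2+\frac1{4c}\int\Big(\xi^{-2}f_r^2+f_r\,\partial_r\dv(\xi y)\Big)\ge\int\xi^{-2}|\partial_rv|^2 .
$$
We insert this bound in \eqref{L-der} and use $|J|\le|v||\partial_rv|$. The result is
$$
\kappa L-tL'\ge\int\Big(\kappa\xi^{-2}|\partial_rv|^2-|X|\,|\partial_rv|\,\big(tr|v|\big)+Y\big(tr|v|\big)^2\Big).
$$
The integrand is nonnegative by Lemma~\ref{lem-algebra}. Hence $(t^{-\kappa}L)'\le0$, as claimed.
\end{proof}

\section{Optimal decay}\label{sect-decay}

In this section, we prove Theorems~\ref{thm-main} and~\ref{thm-open}. The three lemmas of the first subsection hold without symmetry.

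\subsection{Preliminaries}

For $u_0\in\Sigma^1$, set
$$
N(t)=\int|\nabla\phi|^2\rho\quad\mbox{ and }\quad Z(t)=K(t)+64N(t).
$$
The inequalities of Hardy and Sobolev give
\begin{equation}\label{basic}
\|\nabla\phi\|_\infty\le4K\quad\mbox{ and }\quad\|\rho\|_3+\|j\|_{3/2}\le CK .
\end{equation}
Hardy's inequality also shows that $v\mapsto\phi$ is continuous from $H^1$ to $W^{1,\infty}$. Hence $K(t)$ and $N(t)$ depend continuously on $u_0\in\Sigma^1$, locally uniformly in $t>0$.

\begin{lemma}\label{lem-KN}
There is an absolute constant $C_0>0$ such that, for every $u_0\in\Sigma^1$, the functions $K$ and $N$ are locally Lipschitz on $(0,\infty)$ and satisfy, almost everywhere,
\begin{equation}\label{KN}
|K'|\le\frac{2\sqrt{KN}}{t}\quad\mbox{ and }\quad|N'|\le\frac{C_0K^3}{t^2}.
\end{equation}
Moreover, let $\delta=(512\,C_0)^{-1/2}$ and assume that
\begin{equation}\label{small}
Z(T)<\delta\,T^{1/2}\quad\mbox{ for some } T\ge1 .
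\end{equation}
Then $Z(t)\le Z(T)(t/T)^{1/4}$ for all $t\ge T$.
\end{lemma}

\begin{proof}
The integrated form of \eqref{KN} passes to the limit under convergence of the data in $\Sigma^1$. It therefore suffices to prove \eqref{KN} for Schwartz data. The first inequality follows from \eqref{laws} and the Cauchy--Schwarz inequality. For the second, \eqref{laws} gives
$$
t^2N'=2\int(\nabla^2\phi\,\nabla\phi)\cdot j-2\int\rho\,\nabla\phi\cdot\nabla\big(|y|^{-1}*\dv j\big).
$$
By the Calder\'on--Zygmund inequality in $L^3$ and in $L^{3/2}$, each term is bounded in absolute value by $C\|\nabla\phi\|_\infty\|\rho\|_3\|j\|_{3/2}$. By \eqref{basic}, this is at most $CK^3$.

Since $2\sqrt{KN}\le Z/8$, we deduce from \eqref{KN} that
$$
tZ'\le\Big(\frac18+\frac{64\,C_0Z^2}{t}\Big)Z .
$$
Let $[T,T^*)$ be the maximal interval on which $Z(t)<\delta t^{1/2}$. On this interval, $tZ'\le Z/4$. Hence $t^{-1/4}Z$ is nonincreasing there, and so is $t^{-1/2}Z$. By \eqref{small} and continuity, $T^*=\infty$. The conclusion follows.
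\end{proof}

\begin{lemma}\label{lem-log}
Let $u_0\in\Sigma^1$, and assume that $K(t)\le At^b$ for $t\ge1$, where $b<1/2$. Then
\begin{equation}\label{log}
N(t)\le C\quad\mbox{ and }\quad K(t)\le C\log^2(2t)\quad\mbox{ for } t\ge1,
\end{equation}
where $C$ depends only on $A$, $b$, and a bound for $\|u_0\|_2$.
\end{lemma}

\begin{proof}
Increasing $b$ if necessary, we may assume that $1/3<b<1/2$. By \eqref{basic}, $N(1)\le16A^2\|u_0\|_2^2$. The second inequality in \eqref{KN} then gives $N(t)\le Ct^{3b-1}\le Ct^b$. Thus $Z(t)\le Ct^b$, and \eqref{small} holds at a time $T$ controlled by $A$, $b$, and $\|u_0\|_2$.

By Lemma~\ref{lem-KN}, $K(t)\le Ct^{1/4}$ for $t\ge1$. Returning to \eqref{KN}, we get $|N'|\le Ct^{-5/4}$, so $N$ is bounded. Finally, $\big(\sqrt{1+K}\big)'\le\sqrt N/t$, which gives the bound for $K$.
\end{proof}

The next lemma turns the logarithmic bound into asymptotics.

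\begin{lemma}\label{lem-asym}
Let $k\in\{1,2\}$ and $u_0\in\Sigma^k$. Assume that $K(t)\le A\log^2(2t)$ for $t\ge1$. Then the conclusions of Theorem~\ref{thm-main} hold, with $C$ depending only on $A$, $p$, and a bound for $\|u_0\|_{\Sigma^k}$.
\end{lemma}

\begin{proof}
In this proof, $t\ge1$, and $a\lessapprox b$ means that $a\le C\log^m(2t)\,b$ for an absolute exponent $m$ and a constant $C$ as in the statement. Set
$$
S(t)=\int_1^t\phi(\tau)\,\frac{d\tau}{\tau}\quad\mbox{ and }\quad w=e^{iS}v .
$$
By \eqref{eq-v},
\begin{equation}\label{eq-w}
\partial_tw=\frac{i}{2t^2}\,e^{iS}\Delta v .
\end{equation}
We claim that
\begin{equation}\label{w-bounds}
\|w(t)\|_{H^k}\lessapprox1\quad\mbox{ and }\quad\|\partial_tw(t)\|_{H^{k-2}}\lessapprox t^{-2}.
\end{equation}

\medskip
$\bullet$ Case 1: $k=1$. By \eqref{basic}, $\|\nabla S\|_\infty\lessapprox1$. Hence multiplication by $e^{\pm iS}$ has norm $\lessapprox1$ on $H^1$ and, by duality, on $H^{-1}$. Since $\|v\|_{H^1}\lessapprox1$, the claim follows from \eqref{eq-w}.

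\medskip
$\bullet$ Case 2: $k=2$. We have
$$
\|\Delta(\phi v)-\phi\Delta v\|_2=\|2\nabla\phi\cdot\nabla v-4\pi\rho v\|_2\le CK^{3/2}.
$$
Applying $\Delta$ to \eqref{eq-v}, we obtain, first for Schwartz data and then by density,
$$
\|\Delta v(t)\|_2\le\|\Delta v(1)\|_2+C\int_1^tK(\tau)^{3/2}\,\frac{d\tau}{\tau}\lessapprox1 .
$$
Together with \eqref{eq-w}, this gives the second bound in \eqref{w-bounds}. By \eqref{basic}, we also have $\|\nabla S\|_\infty+\|\Delta S\|_3\lessapprox1$. The first bound now follows from $\|v\|_6\lessapprox1$ and
$$
\Delta w=e^{iS}\big(\Delta v+2i\nabla S\cdot\nabla v+i(\Delta S)v-|\nabla S|^2v\big).
$$
The claim is proved.

\medskip
Let $t\le t'\le2t$. By \eqref{w-bounds}, the difference $w(t')-w(t)$ has norm $\lessapprox t^{-1}$ in $H^{k-2}$ and norm $\lessapprox1$ in $H^k$. For both values of $k$, this implies
\begin{equation}\label{w-L2}
\|w(t')-w(t)\|_2\lessapprox t^{-k/2}.
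\end{equation}
The Gagliardo--Nirenberg inequality $\|F\|_p\le C\|F\|_2^{1-\theta_p/k}\|F\|_{H^k}^{\theta_p/k}$ then yields
$$
\|w(t')-w(t)\|_p\lessapprox t^{-(k-\theta_p)/2}.
$$
Since $\theta_p<k$, we may sum over dyadic intervals. We find $w_\infty\in L^2\cap L^p$ such that
\begin{equation}\label{w-limit}
\|w(t)-w_\infty\|_p\lessapprox t^{-(k-\theta_p)/2},\qquad\|w(t)\|_p\le C,\qquad\|w_\infty\|_2=\|u_0\|_2 .
\end{equation}
By \eqref{def-v}, $\|u(t)\|_p=t^{-\theta_p}\|w(t)\|_p$. This and the assumption on $K$ prove \eqref{main-1}.

It remains to identify the phase. Since $|v|=|w|$, Hardy's inequality and \eqref{w-L2} give, for $t\le t'\le2t$,
$$
\|\phi(t')-\phi(t)\|_\infty\le2\,\|w(t')-w(t)\|_2\big(K(t)^{1/2}+K(t')^{1/2}\big)\lessapprox t^{-k/2}.
$$
Thus $\phi(t)$ converges uniformly to a bounded function $\Phi$, and $\|\phi(t)-\Phi\|_\infty\lessapprox t^{-k/2}$. As $\rho(t)\to|w_\infty|^2$ in $L^1$, we have $\Phi=|y|^{-1}*|w_\infty|^2$. The integral $S_\infty=\int_1^\infty(\phi(\tau)-\Phi)\,d\tau/\tau$ converges in $L^\infty$, and
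\begin{equation}\label{S-limit}
\|S(t)-\Phi\log t-S_\infty\|_\infty\lessapprox t^{-k/2}.
\end{equation}
Set $W=e^{-iS_\infty}w_\infty$, so that $|W|=|w_\infty|$. From \eqref{w-limit} and \eqref{S-limit}, we derive
$$
\big\|v(t)-e^{-i\Phi\log t}\,W\big\|_p\lessapprox t^{-(k-\theta_p)/2}.
$$
In view of \eqref{def-v}, this is \eqref{main-2}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}

By Proposition~\ref{pro-mono}, the assumption of Lemma~\ref{lem-log} holds with $b=2/5$. Hence $K(t)\le C\log^2(2t)$ for $t\ge1$, where $C$ depends only on a bound for $\|u_0\|_{\Sigma^1}$. Lemma~\ref{lem-asym} now gives all the assertions. \qed

\subsection{Proof of Theorem~\ref{thm-open}}

Let $u_0\in\cG$. By \eqref{def-G}, Lemma~\ref{lem-log} applies with $b=2a<1/2$, so \eqref{log} holds. If $u_0\in\Sigma^k$, the conclusions of Theorem~\ref{thm-main} follow from Lemma~\ref{lem-asym}.

By \eqref{log}, $Z(t)=O(\log^2t)$, so the strict inequality \eqref{small} holds at some time $T$. Since $Z(T)$ depends continuously on the data, \eqref{small} holds at the same time for all data in a neighborhood of $u_0$ in $\Sigma^1$. By Lemma~\ref{lem-KN}, the corresponding solutions satisfy \eqref{def-G} with $a=1/8$. Hence $\cG$ is open. \qed

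\begin{thebibliography}{99}

\bibitem{BGMMVS} J. Bellazzini, M. Ghimenti, C. Mercuri, V. Moroz, and J. Van Schaftingen, \emph{Sharp Gagliardo--Nirenberg inequalities in fractional Coulomb--Sobolev spaces}, Trans. Amer. Math. Soc. \textbf{370} (2018), 8285--8310.

\bibitem{CG} J. M. Chadam and R. T. Glassey, \emph{Global existence of solutions to the Cauchy problem for time-dependent Hartree equations}, J. Math. Phys. \textbf{16} (1975), 1122--1130.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. \textbf{57} (2004), 987--1014.

\bibitem{DF} J. P. Dias and M. Figueira, \emph{Conservation laws and time decay for the solutions of some nonlinear Schr\"odinger--Hartree equations and systems}, J. Math. Anal. Appl. \textbf{84} (1981), 486--508.

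\bibitem{GV1} J. Ginibre and G. Velo, \emph{On a class of non linear Schr\"odinger equations with non local interaction}, Math. Z. \textbf{170} (1980), 109--136.

\bibitem{GV2} J. Ginibre and G. Velo, \emph{Long range scattering and modified wave operators for some Hartree type equations I}, Rev. Math. Phys. \textbf{12} (2000), 361--429.

\bibitem{HN} N. Hayashi and P. I. Naumkin, \emph{Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations}, Amer. J. Math. \textbf{120} (1998), 369--389.

\bibitem{HO} N. Hayashi and T. Ozawa, \emph{Time decay of solutions to the Cauchy problem for time-dependent Schr\"odinger--Hartree equations}, Comm. Math. Phys. \textbf{110} (1987), 467--478.

\bibitem{Horst} E. Horst, \emph{Symmetric plasmas and their decay}, Comm. Math. Phys. \textbf{126} (1990), 613--633.

\bibitem{IZL} R. Illner, P. F. Zweifel, and H. Lange, \emph{Global existence, uniqueness and asymptotic behaviour of solutions of the Wigner--Poisson and Schr\"odinger--Poisson systems}, Math. Methods Appl. Sci. \textbf{17} (1994), 349--376.

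\bibitem{KP} J. Kato and F. Pusateri, \emph{A new proof of long-range scattering for critical nonlinear Schr\"odinger equations}, Differential Integral Equations \textbf{24} (2011), 923--940.

\bibitem{Lions} P.-L. Lions, \emph{Solutions of Hartree--Fock equations for Coulomb systems}, Comm. Math. Phys. \textbf{109} (1987), 33--97.

\bibitem{MN} A. Mallick and H.-M. Nguyen, \emph{Gagliardo--Nirenberg inequalities in fractional Coulomb--Sobolev spaces for radial functions}, arXiv:2406.06926.

\bibitem{MMVS} C. Mercuri, V. Moroz, and J. Van Schaftingen, \emph{Groundstates and radial solutions to nonlinear Schr\"odinger--Poisson--Slater equations at the critical frequency}, Calc. Var. Partial Differential Equations \textbf{55} (2016), Art. 146.

\bibitem{Nak} K. Nakanishi, \emph{Modified wave operators for the Hartree equation with data, image and convergence in the same space}, Commun. Pure Appl. Anal. \textbf{1} (2002), 237--252.

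\bibitem{NY} T. T. Nguyen and C. You, \emph{Modified scattering for long-range Hartree equations of infinite rank near vacuum}, arXiv:2408.15860.

\bibitem{PX} B. Pausader and M. Xie, \emph{A physical-space approach to modified scattering for the 3D Hartree equation: full-space and Robin half-space}, arXiv:2610.21002.

\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 261--290.

\bibitem{Ruiz} D. Ruiz, \emph{On the Schr\"odinger--Poisson--Slater system: behavior of minimizers, radial and nonradial cases}, Arch. Ration. Mech. Anal. \textbf{198} (2010), 349--368.

\bibitem{SS} \'O. S\'anchez and J. Soler, \emph{Asymptotic decay estimates for the repulsive Schr\"odinger--Poisson system}, Math. Methods Appl. Sci. \textbf{27} (2004), 371--380.

\bibitem{Serre} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.

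\bibitem{VH} T. Van Hoose, \emph{Modified scattering for the Hartree nonlinear Schr\"odinger equation}, arXiv:2407.18411.

\bibitem{Villani} C. Villani, \emph{Hypocoercivity}, Mem. Amer. Math. Soc. \textbf{202} (2009), no. 950.

\bibitem{Xie} M. Xie, \emph{Modified scattering for the 3D Hartree equation with singular external potentials}, arXiv:2610.32939.

\end{thebibliography}

\end{document}
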